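\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\e}{\mathrm{e}}
\newcommand{\D}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\GG}{\mathfrak{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\slim}{\operatorname*{s-lim}}
\newtheorem{claim}{Claim}[section]
\newtheorem{theorem}[claim]{Theorem}
\newtheorem{lemma}[claim]{Lemma}
\newtheorem{proposition}[claim]{Proposition}
\newtheorem{corollary}[claim]{Corollary}
\newtheorem{remark}[claim]{Remark}
\newtheorem{remarks}[claim]{Remarks}
\newenvironment{proof}[1][Proof]{\noindent\textsl{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\begin{document}

\title{Schr\"odinger operators with many-body point interactions:
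asymptotic completeness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\small We consider $N$ particles in $\R^d$, $d=2,3$, with arbitrary masses
and statistics, coupled by two-body point interactions. We prove that
such a system is asymptotically complete whenever it is stable. This
covers all such systems in the plane. In three dimensions it covers,
for instance, any number of fermions interacting with one further
particle of the same mass. The kinetic energy of the interacting states
is infinite, so the completeness theorems for potentials do not apply.
We use a Birman--Schwinger matrix indexed by the collision planes to
control the form domain, and propagation observables which involve only
momenta parallel to the nearby planes.}
\end{quote}

\section{Introduction}

This paper deals with scattering of $N\ge2$ nonrelativistic particles in
$\R^d$, $d=2,3$, which interact only when two of them meet. Their energy
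is formally
\begin{equation}\label{formal}
-\sum_{i=1}^N\frac1{2m_i}\Delta_{x_i}
+\sum_{i<j}\tilde\alpha_{ij}\,\delta(x_i-x_j)\,.
\end{equation}
The collision planes $x_i=x_j$ have codimension $d$, so the $\delta$
functions must be read as boundary conditions. The resulting operators
are known as Ter-Martirosyan--Skornyakov Hamiltonians.

They describe cold gases whose scattering length is much larger than the
range of the forces. Rigorous work has concentrated on their construction
and on the bottom of the spectrum. In the plane they are always bounded
from below \cite{DFT,GH}, and the ground state energy of many bosons has
recently been analyzed in \cite{FS,LW}. In three dimensions three bosons
collapse \cite{MF}, while two species of fermions can be stable
\cite{CDFMT,MS1,MS2}. The spectrum of the $2+1$ fermionic system is
studied in \cite{BMO}.

Our question concerns large times: does every state break up into bound
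clusters which move freely? For short-range potentials this property,
asymptotic completeness, was proved by Sigal and Soffer \cite{SS}; see
also \cite{Gr,Ya,De}. It was extended to hard cores and strongly singular
potentials by Iftimovici \cite{If} and Griesemer \cite{Gri}, whose papers
are the closest to ours. In all these theorems the form domain of the
Hamiltonian lies in $H^1$. For (\ref{formal}) this is false: the momentum
is not bounded relative to the Hamiltonian, and the interaction is not a
perturbation of the kinetic energy. Three-body scattering with zero-range
forces has been approached through integral equations \cite{MF,MMM}, but
we know of no completeness theorem for $N\ge4$ in either dimension.

We shall prove asymptotic completeness for all $N$, all masses and all
couplings. For $d=2$ no assumption is needed. For $d=3$ we assume only
that the system is stable. In particular, there is no singular continuous
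spectrum, and a stable three-dimensional system with negative or infinite
scattering lengths is unitarily equivalent to the free one. The precise
statements are Theorem~\ref{main} and Corollary~\ref{cor}.

We start from the method which Exner and Kondej \cite{EK} applied to an
interaction supported by a hyperplane and finitely many points. They
encode the Hamiltonian in a Birman--Schwinger matrix with one row for each
component of the support, and compare it with the operator in which some
components are removed. In our case the components are the collision
planes; the corresponding quadratic form goes back to \cite{DFT}. The
matrix converts stability into local compactness, for the whole system
and for all its subsystems.

The planes intersect, and removing one is far from a finite-rank
perturbation, so the comparison has to be made dynamically. For this we
borrow the convex function and the propagation observables of Graf
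\cite{Gr}, in the form developed in \cite{Ya,De,HS}, and the wave
operators of Deift and Simon \cite{DS}. That these observables can be
made insensitive to local singularities is also the basis of
\cite{If,Gri}. The new point is that they can be used without any bound
on the full momentum.

Section~2 defines the Hamiltonian and gives its resolvent. In Sec.~3 we
show that the momenta parallel to nearby planes are bounded by the energy,
and we justify the commutator formulae. Section~4 characterizes the bound
states, and Sec.~5 contains the scattering theory. Two geometric arguments
are placed in appendices.

\section{The Hamiltonian}

\subsection{Definition of the Hamiltonian}

We work in a class which is closed under passing to subsystems. A
\emph{system} in a Euclidean space $X$ consists of
\begin{itemize}
\item finitely many distinct subspaces $X_\nu$, $\nu\in\PP$, of
codimension $d$ and with intersection $\{0\}$, called planes;
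\item couplings $\alpha_\nu\in\R\cup\{\infty\}$, where $\infty$ means no
interaction;
\item a finite group $\GG$ of linear isometries which permutes the planes
and preserves the couplings, and a homomorphism $\sigma:\GG\to\{\pm1\}$.
\end{itemize}
For (\ref{formal}) we take $X=\{x:\sum m_ix_i=0\}$ with the squared norm
$2\sum m_i|x_i|^2$, the collision planes, and the permutations of
identical particles, with $\sigma$ given by their statistics. The kinetic
energy is then $p^2$, where $p=-i\nabla$.

The Hilbert space is
$\HH=\{\psi\in L^2(X):\psi\circ\gamma=\sigma(\gamma)\psi,\ \gamma\in\GG\}$,
and $S$ denotes the orthogonal projection onto it. Scalar products are
linear in the second argument. We write $x_\nu$ and $x^\nu$ for the
components of $x$ in $X_\nu$ and $X^\nu:=X_\nu^\perp$. Planes with
$\alpha_\nu<\infty$ are called active, and $\Sigma$ is their union.

Put $g(s)=-\frac1{2\pi}\ln s$ if $d=2$ and $g(s)=\frac1{4\pi s}$ if $d=3$.
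Let $\mathcal C$ be the set of functions with bounded support which are
smooth on $X\setminus\Sigma$, vanish near the intersection of any two
active planes, and have near each active plane the form
\begin{equation}\label{bc}
\psi(x)=\big(g(|x^\nu|)+\alpha_\nu\big)\,\xi_\nu(x_\nu)\,,\qquad
\xi_\nu\in C_0^\infty(X_\nu)\,.
\end{equation}
We call $\xi=(\xi_\nu)$ the charge of $\psi$. The Laplacian, computed on
$X\setminus\Sigma$, maps $\mathcal C$ into $L^2(X)$. It is symmetric
there, because the boundary terms in Green's formula on the cylinders
$|x^\nu|=s$ cancel by (\ref{bc}). Let $\dot H$ be $-\Delta$ on
$\DD:=\mathcal C\cap\HH=S\mathcal C$. Our only hypothesis is stability:
\begin{quote}
(S) For some $c>0$ the operator $\dot H$ with the couplings $\alpha_\nu-c$
is bounded from below.
\end{quote}
We shall see that $\dot H$ itself is then bounded from below. The
Hamiltonian $H$ is its Friedrichs extension. We denote its form by $q$ and
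its form domain by $Q$.

\subsection{The resolvent}

Let $\lambda>0$, and let $\tau_\nu$ be the trace on $X_\nu$, which is
bounded from $H^s(X)$ to $L^2(X_\nu)$ for $s>d/2$. Put
$$G_{\lambda,\nu}=\big(\tau_\nu(p^2+\lambda)^{-1}\big)^*,\qquad
G_\lambda\xi=\sum_\nu G_{\lambda,\nu}\xi_\nu\,,$$
with the sum over active planes. By duality, $G_\lambda$ is bounded from
$\bigoplus L^2(X_\nu)$ to $H^{1/4}(X)$.

The charges of elements of $\DD$ will be called test charges. They do not
depend on the values of the finite couplings. In their $L^2$ closure we
define the symmetric Birman--Schwinger matrix
$$\Gamma_{\nu\nu}(\lambda)=\alpha_\nu+L\big(\sqrt{p_\nu^2+\lambda}\,\big)\,,
\qquad
\Gamma_{\nu\nu'}(\lambda)=-\tau_\nu G_{\lambda,\nu'}\quad(\nu\ne\nu')\,.$$
Here $L(k)=\frac1{2\pi}(\ln\frac k2+\gamma_E)$ for $d=2$, with Euler's
constant $\gamma_E$, and $L(k)=\frac k{4\pi}$ for $d=3$.

\begin{proposition}\label{BS}
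We have $\dot H\ge-\lambda$ if and only if $\Gamma(\lambda)\ge0$ on test
charges. Thus (S) means that $\Gamma(\lambda)\ge c>0$ for some $\lambda$.
In that case let $\Gamma(\lambda)$ also denote the Friedrichs extension.
Then $Q$ consists of the functions $\psi=w+G_\lambda\xi$ with
$w\in H^1\cap\HH$ and $\xi$ in the form domain of $\Gamma(\lambda)$, and
\begin{gather}
q[\psi]+\lambda\|\psi\|^2=\|(p^2+\lambda)^{1/2}w\|^2
+\|\Gamma(\lambda)^{1/2}\xi\|^2,\label{form}\\
(H+\lambda)^{-1}=(p^2+\lambda)^{-1}
+G_\lambda\Gamma(\lambda)^{-1}G_\lambda^*\,.\label{krein}
\end{gather}
The operator $\one_{|x|\le\varrho}(H+\lambda+1)^{-1/2}$ is compact for
every $\varrho$.
\end{proposition}

\begin{proof}
Let $\psi\in\DD$ and $f=(\dot H+\lambda)\psi$. In the sense of
distributions $(p^2+\lambda)\psi=f+\sum\xi_\nu\delta(x^\nu)$, so
$w:=\psi-G_\lambda\xi=(p^2+\lambda)^{-1}f$ belongs to $H^2$. After a
Fourier transformation in $x_\nu$, the operator $G_{\lambda,\nu}$
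multiplies by $\frac1{2\pi}K_0(ks)$ or $\e^{-ks}/4\pi s$, where
$s=|x^\nu|$ and $k^2=p_\nu^2+\lambda$. Both functions equal
$g(s)-L(k)+o(1)$ as $s\to0$. Comparison with (\ref{bc}) gives
$\tau_\nu w=(\Gamma(\lambda)\xi)_\nu$, and hence
$$(\psi,f)=(w,f)+\sum_\nu(\xi_\nu,\tau_\nu w)
=\|(p^2+\lambda)^{1/2}w\|^2+(\xi,\Gamma(\lambda)\xi)\,.$$
We may add to $\psi$ any element of $C_0^\infty(X\setminus\Sigma)\cap\HH$
without changing $\xi$. These functions are dense in $H^1\cap\HH$, as
$d\ge2$. This proves the equivalence.

Now assume $\Gamma(\lambda)\ge c$. The map $(w,\xi)\mapsto w+G_\lambda\xi$
is continuous into $\HH$ for the norm on the right-hand side of
(\ref{form}). It is injective, since no nonzero element of $H^{-1}$ is
supported in $\Sigma$. Taking closures we obtain $Q$ and (\ref{form}).
Formula (\ref{krein}) follows by inserting its right-hand side, applied to
any vector, into the polarized form of (\ref{form}). Finally, (\ref{form})
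controls $\|w\|_{H^1}$ and $\|\xi\|$. Hence $Q$ is continuously embedded
in $H^{1/4}$, and Rellich's theorem gives the compactness.
\end{proof}

From now on we assume (S) and fix $\lambda$ so large that
$\Gamma(\lambda)\ge c$ and $H+\lambda\ge1$. We write
$\|\psi\|_Q^2=q[\psi]+\lambda\|\psi\|^2$. Note that
$Q\subset H^1_{\rm loc}(X\setminus\Sigma)$ continuously, so $p\psi$ is
defined almost everywhere for $\psi\in Q$.

\begin{remarks}\label{cases}\rm
(a) In \cite{DFT,CDFMT,MS1,MS2} the model is defined by (\ref{form}), with
charges in $H^{1/2}$ for $d=3$ and in a logarithmic Sobolev space for
$d=2$; the form of $\Gamma(\lambda)$ is continuous on these spaces. Two
collision planes meet in codimension $d\ge2$ inside each of them, so test
charges are dense there. Our $H$ is therefore the operator associated with
the closure of the form used in those papers.

(b) For $d=2$ the form is bounded from below for all masses and couplings
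\cite{DFT,GH}, so (S) always holds. The reason is that the off-diagonal
entries of $\Gamma(\lambda)$ are bounded uniformly in $\lambda$, while the
diagonal ones grow like $\ln\lambda$.

(c) For $d=3$ consider two species of fermions with masses $1$ and $m$.
The form is bounded from below for every value of the coupling, so that
(S) holds, in the following cases: $2+1$ particles with $m>m^*\approx0.0735$
\cite{CDFMT}; $n+1$ particles with any $n$ and $m\ge0.36$ \cite{MS1}; and
$2+2$ particles with $m$ in an interval approximately equal to
$[0.58,1.73]$ \cite{MS2}.
\end{remarks}

\subsection{Subsystems}

Let $X_a$, $a\in\mathcal A$, be the distinct intersections of planes,
including $X$ and $\{0\}$. For (\ref{formal}) they correspond to the
partitions of the particles into clusters. We write $x=x_a+x^a$ with
$x^a\in X^a:=X_a^\perp$, and put $\PP_a=\{\nu:X_\nu\supset X_a\}$. Let
$\GG^a$ be the subgroup which fixes $X_a$ pointwise. We associate two
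systems with $a$, both with the group $\GG^a$.
\begin{itemize}
\item The first lives in $X^a$ and has the planes $X_\nu\cap X^a$,
$\nu\in\PP_a$. Its objects are denoted by $\HH^a$, $\DD^a$, $S^a$, $H^a$.
\item The second lives in $X$ and arises by setting $\alpha_\nu=\infty$
for $\nu\notin\PP_a$. Its objects are denoted by $\HH_a$, $\DD_a$, $q_a$,
$Q_a$, $H_a$.
\end{itemize}
Thus $\HH\subset\HH_a=\HH^a\otimes L^2(X_a)$. If $X_a=\{0\}$ then
$H^a=H_a=H$. If $X_a=X$ then $H^a=0$ on $\mathbb C$.

\begin{lemma}\label{sub}
Both systems satisfy (S). Moreover, $H^a+\lambda\ge1$ and
$H_a=H^a\otimes1+1\otimes p_a^2$.
\end{lemma}

\begin{proof}
Let $X_a\ne\{0\}$. Choose $z\in X_a$ which lies on no $X_\nu$ with
$\nu\notin\PP_a$ and is fixed by no $\gamma\notin\GG^a$. Take $u\in\DD^a$
and $f\in C_0^\infty(X_a)$. For large $n$ the support of
$v=u\otimes f(\cdot-nz)$ misses those planes and is disjoint from its
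images under those $\gamma$. Then $Sv\in\DD$ has the same Rayleigh
quotient as $v$. Since $\|\nabla f\|/\|f\|$ can be made arbitrarily small,
every lower bound for $\dot H$ is one for $\dot H^a$, whatever the
couplings are.

For $\psi\in\DD_a$ the sections $\psi(\cdot,x_a)$ belong to $\DD^a$, and
$(\psi,\dot H_a\psi)$ is the value of the form of
$H^a\otimes1+1\otimes p_a^2$. The set $\DD_a$ contains
$\DD^a\otimes C_0^\infty(X_a)$, which is a core for that form. The
remaining claims follow.
\end{proof}

Consequently, whatever we prove for $H$ holds also for $H^a$ and $H_a$.
For (\ref{formal}), $H^a$ is the sum of the Hamiltonians of the individual
clusters, so its eigenvectors are spanned by products of cluster bound
states. This is needed only to interpret the result and is shown in
Appendix~B.

\section{Localization and commutators}

\subsection{Flat functions}

For $\ell>0$ let $\Pi_\ell(x)$ be the orthogonal projection onto the
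intersection of those planes for which $|x^\nu|<\ell$. It decreases as
$\ell$ grows. If $\Ran\Pi_\ell(x)=X_a$, then
\begin{equation}\label{near}
|x^a|\le C\ell\qquad\text{and}\qquad
|x^\nu|\ge\ell\quad\text{for }\nu\notin\PP_a\,.
\end{equation}
Let $\FF_\ell$ be the set of real smooth functions such that
$f(x)=f(x_\nu)$ whenever $\nu\in\PP$ and $|x^\nu|<\ell$. We call such
functions flat. Their gradient and Hessian satisfy
\begin{equation}\label{flat}
\nabla f=\Pi_\ell\nabla f\,,\qquad f''=\Pi_\ell f''\Pi_\ell\,.
\end{equation}
Partial derivatives and smooth functions of flat functions are flat. We
shall use a version of Graf's function \cite{Gr,De}, constructed in
Appendix~A.

\begin{lemma}\label{graf}
There are $\ell_1\ge1$ and a $\GG$-invariant $R\in\FF_1$ such that
$R(y)-\frac12|y|^2$ is nonnegative and bounded with all its derivatives,
and the following holds. For $\mu\ge1$ the function
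$r_\mu=(\mu^2+2R)^{1/2}$ satisfies
$$|\nabla r_\mu|\le\frac{\sqrt{2R}}{r_\mu}\,,\qquad
|\partial^\beta r_\mu|\le\frac{C_\beta}{r_\mu}\quad(|\beta|\ge2)\,,\qquad
r_\mu''\ge\frac{\mu^2}{r_\mu^3}\,\Pi_{\ell_1}\,,$$
with $C_\beta$ independent of $\mu$. The functions $r_1-y\cdot\nabla r_1$
and $y\cdot r_1''y$ are bounded.
\end{lemma}

This function also supplies flat cutoffs. Let $C_0=\sup|\nabla R(y)-y|$,
and let $0\le\theta\le1$ be smooth, equal to $0$ on $[0,C_0+1]$ and to $1$
on $[C_0+2,\infty)$. Put
$$\chi_a(y)=\prod_{\nu\notin\PP_a}\theta\big(|(\nabla R(y))^\nu|\big)\,.$$
Then $\chi_a\in\FF_1$ is $\GG^a$-invariant and has bounded derivatives. It
vanishes if $|y^\nu|\le1$ for some $\nu\notin\PP_a$. It equals one if
$|y^\nu|\ge\ell_2:=2C_0+2$ for all such $\nu$.

We also fix a smooth function of $R$, denoted by $Z$, with $0\le Z\le1$,
which equals one for $|y|\le1$ and vanishes for $|y|\ge\ell_3$, where
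$\ell_3\ge2$. We write $Z_\varepsilon(y)=Z(y/\varepsilon)$.

\subsection{Comparison with subsystems}

For flat $f$ put $B_f=\nabla f\cdot p-\frac i2\Delta f$. Both $f$ and
$B_f$ preserve $\mathcal C$. In an integration by parts along a vector
field with values in $\Ran\Pi_\ell$ the cylinders $|x^\nu|=s<\ell$ give no
contribution. Hence $B_f$ is symmetric on $\mathcal C$, and the expression
$E[\psi]=(\psi,(-\Delta+\lambda)\psi)$ satisfies
\begin{equation}\label{ims}
E[f\psi]=\mathrm{Re}\,\big(f^2\psi,(-\Delta+\lambda)\psi\big)
+\big\||\nabla f|\psi\big\|^2,\qquad\psi\in\mathcal C\,.
\end{equation}

\begin{lemma}\label{local}
(a) For every $\ell>0$ we have $\|\Pi_\ell\,p\psi\|\le C_\ell\|\psi\|_Q$
on $Q$.

(b) Let $\chi\in\FF_\ell$ be $\GG^a$-invariant, bounded with all its
derivatives, and zero near each $X_\nu$, $\nu\notin\PP_a$. Then
$\chi:Q\to Q_a$ and $S\chi:Q_a\to Q$ are bounded, with bounds depending
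only on $\ell$ and $\|\chi\|_{C^2}$. Moreover, $\chi D(H)\subset D(H_a)$
and
\begin{equation}\label{first}
H_a\chi\psi=\chi H\psi-2iB_\chi\psi\,,\qquad\psi\in D(H)\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi\in\DD$, so that $\chi\psi\in\DD_a$. Put
$M=1+|\GG|\sup\chi^2$ and
$\kappa=(M-\sum_\gamma(\chi\circ\gamma)^2)^{1/2}$. This function is flat
and $\GG$-invariant, so $\kappa\psi\in\DD$ and $E[\kappa\psi]\ge0$. By
symmetry $E[(\chi\circ\gamma)\psi]=E[\chi\psi]$. Adding (\ref{ims}) for
$\kappa$ and for all $\chi\circ\gamma$ we get
$$|\GG|\,E[\chi\psi]\le M\,E[\psi]+C\|\psi\|^2.$$
Thus $\chi:Q\to Q_a$ is bounded.

Apply this to $\chi=\chi_a(\cdot/L)$ with $\ell_2L<\ell$. By (\ref{near}),
$\chi=1$ near every point at which $\Ran\Pi_\ell=X_a$, and at such points
$|\Pi_\ell p\psi|=|p_a(\chi\psi)|$. Lemma~\ref{sub} gives
$\|p_a(\chi\psi)\|\le\|\chi\psi\|_{Q_a}$. Summing over $a$ we obtain (a).

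Return to a general $\chi$. By (a) and (\ref{flat}), $B_\chi$ is bounded
from $Q$ to $L^2$. For $\varphi\in\DD_a$ and $\psi\in\DD$ we have
$S\chi\varphi\in\DD$ and
$$q(S\chi\varphi,\psi)=(\varphi,-\chi\Delta\psi)
=q_a(\varphi,\chi\psi)+2i(\varphi,B_\chi\psi)\,.$$
The choice $\psi=S\chi\varphi$ shows that $S\chi:Q_a\to Q$ is bounded, so
the outer equality extends to $Q_a\times Q$. For $\psi\in D(H)$ it reads
$q_a(\varphi,\chi\psi)=(\varphi,\chi H\psi-2iB_\chi\psi)$ for all
$\varphi\in Q_a$, which is (\ref{first}).
\end{proof}

The next commutator needs more care, because $\DD$ is known to be a core
only for the form of $H$.

\begin{lemma}\label{second}
Let $f\in\FF_\ell$ be $\GG$-invariant, with bounded derivatives of all
positive orders. Then for $\varphi,\psi\in D(H)$
\begin{equation}\label{comm}
i(H\varphi,B_f\psi)-i(B_f\varphi,H\psi)
=2(p\varphi,f''p\psi)-\tfrac12(\varphi,(\Delta^2f)\psi)\,.
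\end{equation}
\end{lemma}

\begin{proof}
Denote the right-hand side by $c(\varphi,\psi)$. By (\ref{flat}) and
Lemma~\ref{local}(a) it is a bounded form on $Q$. On $\DD$ the identity
follows from the pointwise formula
$i[p^2,B_f]=2p\cdot f''p-\frac12\Delta^2f$ and one integration by parts
along $f''\nabla\psi$.

Let $\phi_s$ be the flow of $\nabla f$, and let
$U_s\psi=(\det\phi_s')^{1/2}\psi\circ\phi_s$ be the corresponding unitary
group. For $|x^\nu|<\ell$ we have $\phi_s(x)=\phi_s(x_\nu)+x^\nu$ and
$\phi_s(x_\nu)\in X_\nu$. Therefore $U_s$ preserves (\ref{bc}) and maps
$\DD$ onto itself, with a charge that depends smoothly on $s$. For
$\varphi,\psi\in\DD$ we may thus differentiate and get
\begin{gather*}
U_s\psi=\psi+i\int_0^sU_uB_f\psi\,\D u\,,\\
q(U_s\varphi,U_s\psi)=q(\varphi,\psi)
+\int_0^sc(U_u\varphi,U_u\psi)\,\D u\,.
\end{gather*}
By Gronwall's lemma $\|U_s\psi\|_Q\le\e^{C|s|}\|\psi\|_Q$. Hence $U_s$ is a
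strongly continuous group on $Q$, and both formulae extend to $Q$. Take
$\varphi,\psi\in D(H)$ and replace $\varphi$ by $U_{-s}\varphi$ in the
second one:
$$(H\varphi,U_s\psi)-(U_{-s}\varphi,H\psi)
=\int_0^sc(U_{u-s}\varphi,U_u\psi)\,\D u\,.$$
Dividing by $s$ and letting $s\to0$ we arrive at (\ref{comm}).
\end{proof}

\section{Spectral analysis}

\subsection{Bound states and thresholds}

Put $\psi_t=\e^{-itH}\psi$. Let $\HH_0$ be the set of slow states,
$$\HH_0=\big\{\psi\in\HH:\ \lim_{t\to\infty}
\|\one_{|x|\ge\varepsilon t}\,\psi_t\|=0\ \text{ for all }
\varepsilon>0\big\}\,.$$
It is a closed subspace invariant under the evolution, so it reduces $H$.
It contains the closed span $\HH_{\rm pp}$ of the eigenvectors. For
potentials the two spaces are known to coincide \cite{De}, and the usual
proof relies on a Mourre estimate. We shall argue directly. The first step
is to show that the clusters in a slow state are almost at rest.

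\begin{lemma}\label{rest}
For $\psi\in\HH_0\cap D(H)$ and $L\ge1$ we have
$$\limsup_{T\to\infty}\frac1T\int_0^T
\|\one_{|x|\le T}\,\Pi_{\ell_1L}\,p\psi_t\|^2\,\D t
\le\frac C{L^2}\,\|\psi\|^2,$$
where $C$ is independent of $\psi$ and $L$.
\end{lemma}

\begin{proof}
Let $f(x)=L\,r_{T/L}(x/L)$ with $T$ large compared to $L$. By
Lemma~\ref{graf}, $f\in\FF_1$ is convex, and
$$f''\ge\frac{\one_{|x|\le T}}{8T}\,\Pi_{\ell_1L}\,,\quad
|\Delta^2f|\le\frac C{L^2T}\,,\quad
|\nabla f|\le\min\Big\{1,\frac{|x|+CL}T\Big\}\,.$$
The derivative of $b(t)=(\psi_t,B_f\psi_t)$ is given by (\ref{comm}).
Integrating it over $[0,T]$ we see that the mean in question is at most
$4b(T)-4b(0)+CL^{-2}\|\psi\|^2$. By Lemma~\ref{local}(a),
$|b(t)|\le C\||\nabla f|\psi_t\|\,\|\psi\|_Q$. As $T\to\infty$, this tends
to zero for $t=0$ by dominated convergence, and for $t=T$ because
$\psi\in\HH_0$.
\end{proof}

Let $\TT$ be the set of thresholds, that is, of all eigenvalues of the
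operators $H^a$ with $X_a\ne\{0\}$. It is countable.

\begin{theorem}\label{slow}
We have $\HH_0=\HH_{\rm pp}$. The set $\TT$ is closed. The eigenvalues of
$H$ outside $\TT$ have finite multiplicity and can accumulate only at
$\TT$.
\end{theorem}

\begin{proof}
Fix $E\notin\TT$. We shall find $\delta,\varrho,C>0$ such that every
$\psi\in\HH_0$ with spectral support in $I=(E-\delta,E+\delta)$ satisfies
\begin{equation}\label{stay}
\|\psi\|\le C\limsup_{T\to\infty}\frac1T\int_0^T
\|\one_{|x|\le\varrho}\,\psi_t\|\,\D t\,.
\end{equation}
Put $n=|\PP|+1$ and $m=n|\mathcal A|$.

\emph{1st step: one subsystem.} Let $X_a\neq\{0\}$ and $\varrho>0$. The
number $E$ is not an eigenvalue of $H^a$. By the compactness in
Proposition~\ref{BS} there is $\eta\in(0,1)$, which we can take the same
for all these $a$, such that
$\|\one_{|x^a|\le\varrho}\one_{[E-\eta,E+\eta]}(H^a)\|\le1/4m$. If
$|H^a-E|>\eta$, then $|H_a-E|>\eta/2$ or $p_a^2>\eta/2$. The spectral
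theorem thus gives, for $v\in D(H_a)$,
$$\|\one_{|x^a|\le\varrho}\,v\|\le\frac{\|v\|}{4m}
+\frac2\eta\big(\|(H_a-E)v\|+\|p_av\|\big)\,.$$
Take $v=\chi_a(x/\ell_1L)u$ with $u\in D(H)$ and $L\ge1$. Wherever the
cutoff is nonzero we have $\Ran\Pi_{\ell_1L}\supset X_a$. Using
Lemma~\ref{local} we obtain
\begin{multline}\label{one}
\|\one_{|x^a|\le\varrho}\,\chi_a(x/\ell_1L)u\|\\
\le\frac{\|u\|}{4m}+\frac2\eta\Big(\|(H-E)u\|+\|\Pi_{\ell_1L}\,pu\|
+\frac CL\|u\|_Q\Big),
\end{multline}
where $C$ does not depend on $\varrho$, $\eta$ and $L$.

\emph{2nd step: covering the space.} Let $1\le L_1<\dots<L_n$, and put
$s_0=1$, $s_k=\ell_1\ell_2L_k$. For each $x$, one of the $n$ intervals
$[s_{k-1},s_k)$ contains none of the numbers $|x^\nu|$. For this $k$ let
$X_a=\Ran\Pi_{s_{k-1}}(x)$. By (\ref{near}) we have
$|x^a|\le\varrho_k:=Cs_{k-1}$, and $|x^\nu|\ge s_k$ for all
$\nu\notin\PP_a$. Hence $\chi_a(x/\ell_1L_k)=1$. It follows that
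\begin{equation}\label{cover}
\|u\|\le\|\one_{|x|\le\varrho_n}u\|+\sum_{k=1}^n\sum_{X_a\ne\{0\}}
\|\one_{|x^a|\le\varrho_k}\,\chi_a(x/\ell_1L_k)u\|\,.
\end{equation}
Let $\eta_k$ be the number which the first step assigns to $\varrho_k$. It
depends on $L_{k-1}$ but not on $L_k$.

\emph{3rd step: the time average.} Let $\psi$ be as above, with
$\|\psi\|=1$ and $\delta\le1$. Take $u=Z(\ell_3x/T)\psi_t$ with
$0\le t\le T$. By Lemma~\ref{local} we have $\|u\|_Q\le C_E$ and
\begin{gather*}
\|(H-E)u\|\le\delta+O(T^{-1})\,,\\
\|\Pi_{\ell_1L}\,pu\|\le
\|\one_{|x|\le T}\,\Pi_{\ell_1L}\,p\psi_t\|+O(T^{-1})\,.
\end{gather*}
The mean of $\|u\|$ over $[0,T]$ tends to one, because $\psi\in\HH_0$.
Insert (\ref{one}) into (\ref{cover}), average in $t$, and use
Lemma~\ref{rest}. This gives
$$1\le\limsup_{T\to\infty}\frac1T\int_0^T
\|\one_{|x|\le\varrho_n}\psi_t\|\,\D t+\frac14
+\sum_{k=1}^n\frac{2m}{\eta_k}\Big(\delta+\frac{C'_E}{L_k}\Big),$$
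where $C'_E$ depends only on $E$ and the system. Choose $L_1,\dots,L_n$
large, one after another, and then $\delta$ small, so that the last sum is
at most $\frac14$. This proves (\ref{stay}).

\emph{4th step: conclusions.} The operator
$\one_{|x|\le\varrho}\one_I(H)$ is compact. If $\psi$ has a continuous
spectral measure, the right-hand side of (\ref{stay}) therefore vanishes
by the RAGE theorem \cite[Thm.~XI.115]{RS}. So the spectral measure of any
vector in $\HH_0\ominus\HH_{\rm pp}$ is carried by $\TT$. It is continuous
and $\TT$ is countable, hence the vector is zero.

For a normalized eigenvector with eigenvalue in $I$, (\ref{stay}) gives
$\|\one_{|x|\le\varrho}\psi\|\ge1/C$. By compactness, only finitely many
orthonormal vectors of this kind exist. Applying this to $H^a$, whose
thresholds belong to $\TT$, we see that $\TT$ is closed.
\end{proof}

\subsection{Scaling}

A dilation changes only the couplings, and these enter $\Gamma(\lambda)$
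additively. This restricts the position of the eigenvalues.

\begin{proposition}\label{scal}
Let $X\ne\{0\}$. If $d=2$, all eigenvalues of $H$ are negative. If $d=3$
and all $\alpha_\nu\ge0$, then $H$ has no eigenvalues.
\end{proposition}

\begin{proof}
In this proof we indicate the couplings as an argument of $H$ and $q$. Let
$\psi^{(s)}$ be the function $\psi(\e^s\cdot)$, normalized so that the map
is unitary. By (\ref{bc}) this map transforms $\e^{2s}H(\alpha)$ into
$H(\alpha(s))$, where $\alpha(s)=\alpha-s/2\pi$ for $d=2$ and
$\alpha(s)=\e^s\alpha$ for $d=3$. The charge $\xi^{(s)}$ is a multiple of
$\xi(\e^s\cdot)$, and it tends to $\xi$ in $L^2$ as $s\to0$. By
Proposition~\ref{BS} all these operators have the form domain $Q$, and
$$q(\alpha(s))[\psi]-q(\alpha)[\psi]
=\sum_\nu(\alpha_\nu(s)-\alpha_\nu)\|\xi_\nu\|^2.$$
Let $H\psi=E\psi$ with $\|\psi\|=1$. Evaluating both forms on the pair
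$(\psi^{(s)},\psi)$ we get
$$(\e^{2s}-1)E\,(\psi^{(s)},\psi)
=\sum_\nu(\alpha_\nu(s)-\alpha_\nu)(\xi^{(s)}_\nu,\xi_\nu)\,.$$
Divide by $s$ and let $s\to0$. For $d=2$ the result is
$E=-\|\xi\|^2/4\pi$. If $\xi=0$, then $\psi\in H^1$ and
$\|\nabla\psi\|^2=E=0$, which is impossible.

For $d=3$ the result is $2E=A:=\sum\alpha_\nu\|\xi_\nu\|^2\ge0$. On the
other hand,
$$E+(\e^s-1)A=q(\alpha(s))[\psi]\ge-\lambda\e^{2s},$$
and $s\to-\infty$ gives $E\ge A$. Thus $E=A=0$, so all $\alpha_\nu\xi_\nu$
vanish, and $q(\alpha)[\psi^{(s)}]=q(\alpha(s))[\psi^{(s)}]=0$ for every
$s$. As $s\to\infty$ the unit vectors $\psi^{(s)}$ stay bounded in $Q$ and
concentrate at the origin. This contradicts the compactness in
Proposition~\ref{BS}.
\end{proof}

\section{Scattering}

\subsection{A propagation estimate}

In this section $t\ge1$ and $y=x/2t$. Let $f$ be either a compactly
supported flat function or one of the functions
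$\varepsilon r_1(\cdot/\varepsilon)$. Put
$$F=2tf(y)\,,\qquad h=f(y)-y\cdot\nabla f(y)\,,\qquad
\Phi_f(t)=h+B_F\,.$$
As functions of $x$, both $F$ and $h$ are flat, and
$$\partial_tF=2h\,,\qquad\partial_th=\frac1t\,y\cdot f''(y)y\,,\qquad
\nabla_xh=-\frac1{2t}f''(y)y\,.$$
By Lemmas~\ref{graf} and \ref{local}(a), the symmetric operators
$\Phi_f(t):Q\to L^2$ are uniformly bounded. They are strongly
differentiable, with the derivative $\partial_th+2B_h$. If $f$ is
$\GG$-invariant, (\ref{first}) and (\ref{comm}) show that the Heisenberg
derivative of $\Phi_f$ is the form
$\partial_th+4B_h+2p\cdot F''p-\frac12\Delta^2F$. Collecting terms we get,
for $\varphi,\psi\in D(H)$,
\begin{equation}\label{heis}
\frac\D{\D t}(\varphi_t,\Phi_f\psi_t)
=\frac1t\big((p-y)\varphi_t,f''(y)(p-y)\psi_t\big)
-\frac{(\varphi_t,(\Delta^2f)(y)\psi_t)}{16t^3}\,.
\end{equation}
The first term on the right is an absolutely convergent integral, since
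$f''y$ and $y\cdot f''y$ are bounded.

\begin{lemma}\label{prop}
For all $K,\ell>0$ and $\psi\in D(H)$,
$$\int_1^\infty\big\|\one_{|y|\le K}\,\Pi_\ell(y)(p-y)\psi_t\big\|^2\,
\frac{\D t}t\le C_{K,\ell}\,\|\psi\|_Q^2\,.$$
\end{lemma}

\begin{proof}
Take $f=\varepsilon r_1(\cdot/\varepsilon)$ with $\varepsilon\ell_1\le\ell$.
Then $f''\ge c\,\one_{|y|\le K}\Pi_\ell$ with some $c>0$. Put
$\varphi=\psi$ in (\ref{heis}) and integrate, using the uniform bound on
$\Phi_f$.
\end{proof}

\begin{proposition}\label{ds}
Let $J\in\FF_\ell$ be $\GG^a$-invariant, with compact support disjoint
from all $X_\nu$, $\nu\notin\PP_a$. Then the limits
$$\slim_{t\to\infty}\e^{itH_a}J(y)\e^{-itH}\,,\qquad
\slim_{t\to\infty}\e^{itH}SJ(y)\e^{-itH_a}$$
exist on $\HH$ and $\HH_a$, respectively.
\end{proposition}

\begin{proof}
Let $\psi\in D(H)$ and $\varphi\in D(H_a)$, and write now
$\varphi_t=\e^{-itH_a}\varphi$. For small $L$ the function
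$\chi=\chi_a(\cdot/L)$ equals one near the support of $J(\cdot/2t)$ for
all $t\ge1$. On this support $\psi_t$ coincides with
$\chi\psi_t\in D(H_a)$, and $H\psi_t$ with $H_a\chi\psi_t$, by
(\ref{first}). The commutator formulae for $H_a$ therefore show that
$\omega(t)=(\varphi_t,\Phi_J\psi_t)$ obeys (\ref{heis}) with $f=J$.

Let the support of $J$ lie in the ball of radius $K$. Denote by
$I_s(\psi)^2$ the part of the integral in Lemma~\ref{prop} over
$[s,\infty)$, and define $I_s(\varphi)$ in the same way for $H_a$. By
(\ref{flat}) and the Schwarz inequality,
$$|\omega(t)-\omega(s)|\le C\,I_s(\varphi)I_s(\psi)
+Cs^{-2}\|\varphi\|\|\psi\|\,,\qquad t\ge s\,.$$
Thus for fixed $\psi$ the function $\omega$ converges as $t\to\infty$,
uniformly in $\|\varphi\|_{Q_a}\le1$. Furthermore, (\ref{first}) gives
$$\frac\D{\D t}\big[t\,(\varphi_t,J(y)\psi_t)\big]=\omega(t)\,,$$
so $(\varphi_t,J(y)\psi_t)$ converges with the same uniformity. In other
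words, $u(t)=\e^{itH_a}J(y)\psi_t$ converges in the dual space $Q_a^*$. It
is bounded in $Q_a$ by Lemma~\ref{local}(b). The inequality
$\|v\|^2\le\|v\|_{Q_a}\|v\|_{Q_a^*}$ now shows that $u(t)$ is Cauchy in
$\HH_a$.

For fixed $\varphi$ the convergence is uniform in $\|\psi\|_Q\le1$. The
same argument, with the bound on $SJ:Q_a\to Q$, gives the second limit.
Both limits extend to all vectors by density.
\end{proof}

\subsection{Asymptotic completeness}

The outgoing and incoming states of the cluster decomposition $a$ form the
space $\tilde\KK_a=\HH^a_{\rm pp}\otimes L^2(X_a)$. Let $\GG_a$ be the
subgroup which maps $X_a$ onto itself; for (\ref{formal}) it also
exchanges identical clusters. Put
$$\KK_a=\{\varphi\in\tilde\KK_a:\ \varphi\circ\gamma=\sigma(\gamma)\varphi
\ \text{ for }\gamma\in\GG_a\}\,.$$
For $X_a=\{0\}$ this is $\HH_{\rm pp}$. We can now state the main result.

\begin{theorem}\label{main}
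Assume (S). Then the wave operators
$$W_a^\pm=\slim_{t\to\pm\infty}\e^{itH}S\,\e^{-itH_a}$$
exist on $\tilde\KK_a$ for every $a$. If $a$ runs through one
representative of each $\GG$-orbit in $\mathcal A$, the operators
$$W^\pm:\bigoplus_a\KK_a\to\HH\,,\qquad
W^\pm(\varphi_a)=\sum_a[\GG:\GG_a]^{1/2}\,W_a^\pm\varphi_a\,,$$
are unitary and intertwine $\bigoplus_aH_a$ with $H$. In particular, for
every $\psi\in\HH$ there are unique $\varphi_a^\pm\in\KK_a$ such that
$$\lim_{t\to\pm\infty}\Big\|\e^{-itH}\psi
-\sum_aS\,\e^{-itH_a}\varphi_a^\pm\Big\|=0\,.$$
\end{theorem}

\begin{proof}
Complex conjugation reverses time, so we consider $t\to+\infty$ and drop
the sign. The intertwining property follows from the existence of the
limits.

\emph{1st step: existence.} For $J\in C_0(X)$ and $\varphi\in\tilde\KK_a$
we have
\begin{equation}\label{vel}
\lim_{t\to\infty}\big\|J(y)\e^{-itH_a}\varphi
-\e^{-itH_a}J(p_a)\varphi\big\|=0\,.
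\end{equation}
Indeed, it suffices to take $\varphi=u\otimes f$ with an eigenvector $u$
of $H^a$. Then $y^a$ can be replaced by zero, and what remains is the
standard statement for the free motion in $X_a$.

Let $X_a^\circ$ be the set of points of $X_a$ which lie on no $X_\nu$,
$\nu\notin\PP_a$. It has full measure in $X_a$. For
$J=Z_K\,\chi_a(\cdot/L)$ the operators $J(p_a)$ therefore tend strongly to
one as $K\to\infty$ and $L\to0$. By (\ref{vel}) and Proposition~\ref{ds},
the limit defining $W_a$ exists on each vector $J(p_a)\varphi$, and hence
on all of $\tilde\KK_a$.

\emph{2nd step: isometry.} For $a\ne b$ the sets $X_a^\circ$ and
$X_b^\circ$ are disjoint. Let $\varphi\in\tilde\KK_a$ and
$\varphi'\in\tilde\KK_b$ have their momenta $p_a$ and $p_b$ in compact
subsets of these sets. Using (\ref{vel}) with a $J$ equal to one on the
first subset and to zero on the second, we get
$(\e^{-itH_a}\varphi,\e^{-itH_b}\varphi')\to0$. By density this holds for
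all $\varphi\in\tilde\KK_a$ and $\varphi'\in\tilde\KK_b$. Now expand $S$
as an average over $\GG$ in
$$(W_a\varphi,W_b\varphi')=\lim_{t\to\infty}
(\e^{-itH_a}\varphi,S\,\e^{-itH_b}\varphi')\,.$$
Only the elements which map $X_a$ onto $X_b$ contribute. So the product
vanishes for different orbits, and it equals
$(\varphi,\varphi')/[\GG:\GG_a]$ for $a=b$ and $\varphi,\varphi'\in\KK_a$.
Thus $W$ is an isometry.

Symmetrization over $\GG_a$ commutes with $H_a$ and is absorbed by $S$,
whence $W_a\tilde\KK_a=W_a\KK_a$. This space depends only on the orbit of
$a$. The closed subspace $\Ran W$ therefore contains every
$W_a\tilde\KK_a$, and in particular $\HH_{\rm pp}$.

\emph{3rd step: small and large velocities.} By Proposition~\ref{ds} with
$X_a=\{0\}$, the limits
$$P_\varepsilon=\slim_{t\to\infty}\e^{itH}Z_\varepsilon(y)\e^{-itH}$$
exist, and $0\le P_\varepsilon\le1$. For
$\ell_3\varepsilon'\le\varepsilon$ we have
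$P_{\varepsilon'}\le P_\varepsilon$ and
$P_\varepsilon P_{\varepsilon'}=P_{\varepsilon'}$. Along the sequence
$\varepsilon=\ell_3^{-n}$ these operators thus converge strongly to some
$P_0$, and $P_\varepsilon P_0=P_0$ for all $\varepsilon$. The last relation
means that $\Ran P_0\subset\HH_0$, so $\Ran P_0\subset\HH_{\rm pp}$ by
Theorem~\ref{slow}.

Next let $\psi\in D(H)$, $K,T\ge1$ and $f=Z_K(x/2T)$. By (\ref{first}) and
Lemma~\ref{local}(a),
$$\big|(\psi_T,f\psi_T)-(\psi,f\psi)\big|
\le2\int_0^T|(\psi_t,B_f\psi_t)|\,\D t\le\frac CK\,\|\psi\|_Q^2\,.$$
Letting $T\to\infty$ we find $(\psi,(1-P_K)\psi)\le C\|\psi\|_Q^2/K$.
Hence $P_K\to1$ strongly as $K\to\infty$. It remains to prove that
$\psi':=(P_K-P_\varepsilon)\psi$ belongs to $\Ran W$ whenever $\psi\in\HH$
and $0<\varepsilon<K$.

\emph{4th step: induction.} We use induction on $\dim X$, the case
$X=\{0\}$ being trivial. The function $Z_K-Z_\varepsilon$ is supported in
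$|y|\ge\varepsilon$. By (\ref{near}), if $L$ is small then
$\Theta=\sum_{X_a\ne\{0\}}\chi_a(\cdot/L)$ is at least one on that set.
The functions
$$J_a=(Z_K-Z_\varepsilon)\,\chi_a(\cdot/L)\,\Theta^{-1},\qquad
X_a\ne\{0\}\,,$$
satisfy the assumptions of Proposition~\ref{ds} and add up to
$Z_K-Z_\varepsilon$. Hence there are $\varphi_a\in\HH_a$ such that
\begin{equation}\label{clust}
\e^{-itH}\psi'=\sum_{X_a\ne\{0\}}J_a(y)\psi_t+o(1)
=\sum_{X_a\ne\{0\}}\e^{-itH_a}\varphi_a+o(1)\,.
\end{equation}
Approximate each $\varphi_a$ by a finite sum of products $u\otimes f$ with
$u\in\HH^a$ and $f\in L^2(X_a)$. Since $\dim X^a<\dim X$, the theorem
holds for $H^a$. Applying it to $u$ and multiplying by $\e^{-itp_a^2}f$ we
obtain
$$\e^{-itH_a}(u\otimes f)=\sum_{X_b\supset X_a}S^a\,\e^{-itH_b}\varphi_{ab}
+o(1)\,,\qquad\varphi_{ab}\in\tilde\KK_b\,.$$
Insert this into (\ref{clust}), apply $\e^{itH}S$, and use $SS^a=S$. In
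the limit $t\to\infty$ we see that $\psi'$ is arbitrarily close to sums of
vectors $W_b\varphi_{ab}$. As $\Ran W$ is closed, it contains $\psi'$.
\end{proof}

\begin{corollary}\label{cor}
The Hamiltonian (\ref{formal}) is asymptotically complete, and has no
singular continuous spectrum, in the following cases:

(i) $d=2$, for any number of particles, any masses, any couplings and any
statistics;

(ii) $d=3$, whenever (S) holds, in particular for the fermionic systems of
Remark~\ref{cases}(c).

\noindent In case (ii), if all $\alpha_\nu\ge0$, the M\o ller operators
$\slim_{t\to\pm\infty}\e^{itH}\e^{-itp^2}$ are unitary on $\HH$.
\end{corollary}

\begin{proof}
For $X_a\ne\{0\}$ the operator $H_a$ is absolutely continuous, so the
first claims follow from Theorem~\ref{main} and Remarks~\ref{cases}. If
$d=3$ and all $\alpha_\nu\ge0$, Proposition~\ref{scal} applied to the
operators $H^a$ shows that $\KK_a=\{0\}$ unless $X_a=X$. For $X_a=X$ we
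have $\KK_a=\HH$ and $H_a=p^2$.
\end{proof}

\begin{remark}\rm
We do not decide which three-dimensional systems satisfy (S); the theorem
applies to each one that does. Realizations which are unbounded from
below, such as those of \cite{MF} for three bosons, are not covered.
Neither are additional long-range forces.
\end{remark}

\section*{Appendix A: Proof of Lemma~\ref{graf}}

Put $\rho_a=K^{\dim X^a}$ with a large $K$, and let
$$2R_0(y)=\max_a\big(\rho_a+|y_a|^2\big)
=|y|^2+\max_a\big(\rho_a-|y^a|^2\big)\,.$$
This function is convex and $\GG$-invariant. The last maximum is bounded,
and it is at least one because $X_a=X$ is allowed. We say that $a$ is
dominant at $y$ if it attains the maximum; in that case
$|y^a|^2\le\rho_a$. Outside a closed null set there is exactly one
dominant element, $a(y)$.

Let $a$ be dominant at $y$, let $\nu\notin\PP_a$, and put
$X_c=X_a\cap X_\nu$. Then $\rho_c\ge K\rho_a$ and
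$|y^c|^2\le C(|y^a|^2+|y^\nu|^2)$, where $C$ depends only on the planes.
Since $\rho_c-|y^c|^2\le\rho_a$, we get
$C|y^\nu|^2\ge(K-1-C)\rho_a$. We fix $K$ so large that this implies
$|y^\nu|\ge2$. On the set $|y^\nu|<2$ only elements with
$X_a\subset X_\nu$ are then dominant, so $R_0$ depends only on $y_\nu$
there.

Let $R=R_0*\eta$, where $\eta\ge0$ is a radial mollifier supported in the
unit ball. Then $R\in\FF_1$, and $b=R-\frac12|y|^2$ is nonnegative and
bounded with all its derivatives. Define a matrix $M(y)$ by
$$e\cdot M(y)e=\int\eta(y-z)\,|e_{a(z)}|^2\,\D z\,.$$
The distributional Hessian of the convex function $R_0$ is a positive
measure, so it dominates its restriction to the open set where $R_0$ is
smooth. Hence $R''\ge M$.

Take $\ell_1>1+\max_a\sqrt{\rho_a}$. If $|z-y|\le1$, then
$|y^\nu|<\ell_1$ for all $\nu\in\PP_{a(z)}$, so
$\Ran\Pi_{\ell_1}(y)\subset X_{a(z)}$. This gives $M\ge\Pi_{\ell_1}$.

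Since $\nabla R(y)=\int\eta(y-z)z_{a(z)}\,\D z$, the Schwarz inequality
yields
$$(e\cdot\nabla R)^2\le2R\;e\cdot Me\,.$$
As $M\le1$, this proves the gradient bound. It also gives
$$r_\mu''=\frac{R''}{r_\mu}-\frac{\nabla R\otimes\nabla R}{r_\mu^3}
\ge\Big(\frac1{r_\mu}-\frac{2R}{r_\mu^3}\Big)M
\ge\frac{\mu^2}{r_\mu^3}\,\Pi_{\ell_1}\,.$$
A derivative of $r_\mu$ is a sum of terms
$r_\mu^{1-2j}\,\partial^{\beta_1}R\cdots\partial^{\beta_j}R$. The first
derivatives of $R$ are at most $r_\mu$ and the higher ones are bounded.
For total order at least two, each term is therefore $O(r_\mu^{-1})$.

Finally, fix $y$ and let $X_c$ be the intersection of all $X_a$ such that
$a$ is dominant somewhere within distance two of $y$. Then $|y^c|\le C$,
and near $y$ the function $b$ depends only on the component in $X^c$.
Hence $y\cdot\nabla b$ and $y\cdot b''y$ are bounded. The last claim of
the lemma follows from $r_1^2=|y|^2+O(1)$ and the identities
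\begin{gather*}
r_1-y\cdot\nabla r_1=\frac{1+2b-y\cdot\nabla b}{r_1}\,,\\
y\cdot r_1''y=\frac{|y|^2+y\cdot b''y}{r_1}
-\frac{(|y|^2+y\cdot\nabla b)^2}{r_1^3}\,.
\end{gather*}

\section*{Appendix B: Independent clusters}

Consider (\ref{formal}) and a partition $a$. Let $H'$ be the tensor sum of
the Hamiltonians of its clusters. We show that $H'=H^a$. Fixing the
variables of all clusters but one, we see that $\DD^a$ lies in the form
domain of $H'$ and that the two forms agree on it. So it suffices to
approximate by elements of $\DD^a$ a product $u$ of functions from the
domains $\DD$ of the clusters, because such products span a form core of
$H'$.

Let $0\le\vartheta\le1$ be smooth, equal to one on $[0,1]$ and to zero on
$[2,\infty)$. Put
$$\zeta_n=\prod_{\nu,\nu'}\Big(1-\frac1n\sum_{k=n+1}^{2n}
\vartheta(2^k|x^\nu|)\,\vartheta(2^k|x^{\nu'}|)\Big),$$
with the product over pairs of active planes from different clusters. The
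function $u$ vanishes near the intersection of two active planes of the
same cluster. Hence for large $n$, on the support of $u$, the function
$\zeta_n$ is independent of $x^\nu$ near each active $X_\nu$. It follows
that $\zeta_nu\in\DD^a$.

The gradient of the $k$th summand is $O(2^k)$. It is supported where
$2^{-k}\le\max\{|x^\nu|,|x^{\nu'}|\}\le2^{1-k}$, and by (\ref{bc}) the
integral of $|u|^2$ over this set is $O(4^{-k})$. For different $k$ these
sets have disjoint interiors, so $\||\nabla\zeta_n|u\|^2=O(1/n)$. Applying
(\ref{ims}) in each cluster we find that the form of $H'$ takes on
$(1-\zeta_n)u$ the value
$$\mathrm{Re}\,\big((1-\zeta_n)^2u,H'u\big)
+\big\||\nabla\zeta_n|u\big\|^2.$$
This tends to zero, as does $\|(1-\zeta_n)u\|$, because $\zeta_n\to1$
boundedly almost everywhere.

\end{document}
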